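\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,theorem}
\usepackage[T1]{fontenc}
\theoremstyle{change}
\newtheorem{thm}{Theorem.}
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{cor}[thm]{Corollary.}
\newcommand{\proof}{\textbf{Proof. }}
\newcommand{\proofend}{\hfill$\Box$\medskip}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\db}{\overline\partial}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\Ker}{{\rm Ker}\,}
\newcommand{\pd}{{\rm pd}\,}
\newcommand{\sect}[2]{\vspace{1cm}\centerline{\textbf{\S#1 \, #2}}\vspace{.5cm}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\textbf{\large Drury-Arveson shifts and finite free resolutions}}

\vspace{1cm}

\begin{center}
\parbox{12cm}{\small
Let $H_1(\B)$ be the Drury-Arveson space on the unit ball $\B\subset\C^n$. We prove a Hilbert space version of Hilbert's syzygy theorem: every pure commuting row contraction $T\in L(H)^n$ has an exact resolution of length at most $2n$ by vector-valued Drury-Arveson shifts and bounded multipliers. No grading, finite generation or regularity is assumed. If $T$ is not pure, it suffices to add a spherical unitary in degree zero. For $n=1$, such a resolution is provided by the Wold decomposition. For $n\ge2$, Hilbert's bound $n$ fails: we construct tuples which need length at least $\lfloor 3n/2\rfloor$.}
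\end{center}

\sect{1}{Introduction}

Let $T\in L(H)$ be a contraction. Applying the {\it Wold decomposition} to the minimal isometric dilation of $T$, and again to its restriction to the orthogonal complement of $H$, one obtains an exact sequence of intertwining operators
\[
0\longrightarrow H^2(\mathbb D,\E_1)\longrightarrow H^2(\mathbb D,\E_0)\oplus U\longrightarrow H\longrightarrow0,
\]
where $U$ carries a unitary operator. This is the Sz.-Nagy--Foias model. The sequence stops because the restriction of a shift to an invariant subspace is a shift. The subject of this paper is the corresponding finiteness theorem for commuting tuples.

We use the language of Douglas and Paulsen \cite{DP}. A {\it Hilbert module} is a separable Hilbert space $H$ with a commuting tuple $T\in L(H)^n$, and a {\it module map} is a bounded intertwining operator. A commuting row contraction is {\it pure} if $\sigma_T^p(1_H)\to0$ strongly, where $\sigma_T(X)=\sum_iT_iXT_i^*$. For $m>0$, let $H_m(\B,\E)$ be the space of $\E$-valued analytic functions on $\B$ with reproducing kernel $(1-\langle z,w\rangle)^{-m}1_\E$. The modules $H_1(\B,\E)$ with the tuple $M_z$ are called {\it free}.

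The Wold decomposition of Eschmeier and Langend\"orfer \cite{EL} characterizes the direct sums of a shift on $H_m(\B,\E)$ and a spherical coisometry. For $n\ge2$, its hypotheses do not pass to invariant subspaces, even when $m=1$. What remains true is that each pure commuting row contraction is a quotient of a free module \cite{MV,A1}, and that the kernel of the quotient map is the range of a partially isometric multiplier \cite{MT,A2}. Iteration yields the {\it inner resolution} of $H$. Arveson \cite{A2} introduced it, asked whether it obeys Hilbert's syzygy theorem, and found that the analogy breaks down. Douglas, Foias and Sarkar \cite{DFS} proved that, for $n\ge2$, an inner resolution can be finite only if $H$ is free.

This leaves open whether finite resolutions exist when the connecting maps are arbitrary multipliers. The minimal length of such resolutions, and its relation to the inner resolution, is the subject of a question recorded in \cite{Sa}. The closest positive result known to us is due to Arveson \cite{A3}. It gives finite resolutions, with finite multiplicities, for finitely generated graded modules. But these are only weakly exact: each range is dense in the next kernel. The quasi-free resolutions of Douglas and Misra \cite{DM} are weak resolutions as well and need not terminate. Greene \cite{Gr} identified the homology of the inner resolution, localized at a point of $\B$, with Koszul homology.

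We show that every commuting row contraction admits an exact sequence
\[
0\to H_1(\B,\E_{2n})\to\cdots\to H_1(\B,\E_1)\to H_1(\B,\E_0)\oplus U\to H\to0
\]
of module maps. Here $U$ carries a {\it spherical unitary}, that is, a commuting normal tuple with spectrum in $\partial\B$, and $U=0$ if $T$ is pure. The spaces $\E_p$ may be infinite dimensional. The result applies in particular to all invariant subspaces and all quotients of the Drury-Arveson, Hardy and Bergman shifts. It implies that the inner resolution, although infinite, splits from degree $2n$ on.

One might expect Hilbert's bound $n$ instead of $2n$. We show that this is false for each $n\ge2$. A backward Bergman shift in $\lfloor n/2\rfloor$ variables, completed by zeros, has no free resolution of length less than $\lfloor 3n/2\rfloor$. We do not determine the optimal bound between these two numbers.

The proof uses one construction twice. We complete the Koszul complex of $z-T$ in Besov norms with operator-valued weights. This resolves $H$ in $n$ steps by spaces of analytic functions. We then apply the same construction to each of these function spaces. The resulting modules consist of functions of two variables $z,\lambda\in\B$, and a Bergman projection in $\lambda$ exhibits them as direct summands of free modules in $z$. The replacement of a tuple by a Koszul complex of function spaces is the idea behind the sheaf models in \cite{EP}. The main work here is to find norms for which this complex is exact and consists of modules similar to row contractions.

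\sect{2}{Weighted Besov spaces}

From now on let $n\ge2$. We put $\rho(z)=1-|z|^2$ and $\delta_y(z)=|1-\langle z,y\rangle|$ for $y\in\overline\B$. Let $\varphi_a$ be the involutive automorphism of $\B$ which exchanges $0$ and $a$, let $E(a)=\{z;\ |\varphi_a(z)|\le1/2\}$, and let $d\tau=\rho^{-n-1}dV$ be the invariant measure. We recall from \cite{Ru} that
\begin{equation}\label{moeb}
1-\langle\varphi_a(z),\varphi_a(y)\rangle=\frac{\rho(a)(1-\langle z,y\rangle)}{(1-\langle z,a\rangle)(1-\langle a,y\rangle)}.
\end{equation}
We also use that $|z-y|^2\le2\delta_y(z)$, and that $\rho(z)\asymp\delta_a(z)\asymp\rho(a)$ for $z\in E(a)$.

The norm of $H_m(\B,\E)$ is given by $\|f\|_m^2=\sum_\alpha\alpha!\,\|f_\alpha\|^2/(m)_{|\alpha|}$, where $(m)_x=\Gamma(m+x)/\Gamma(m)$. If $N=\sum_iz_i\partial_i$ is the radial derivative, then
\begin{equation}\label{shift}
\|(N+1)^tf\|_{m+2t}\asymp\|f\|_m\qquad(m>0,\ m+2t>0).
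\end{equation}
For $m>n$, $\|\cdot\|_m$ is the $L^2$-norm for the probability measure $d\mu_m=c_m\rho^md\tau$, where $c_m=\Gamma(m)/(\pi^n\Gamma(m-n))$. We write
\[
P_mg(z)=\int_\B(1-\langle z,\zeta\rangle)^{-m}g(\zeta)\,d\mu_m(\zeta)
\]
for the Bergman projection.

Let $T$ be a commuting row contraction. {\it Drury's inequality} \cite{Dr,A1} states that $\|\psi(T)\|$ is at most the multiplier norm of $\psi$ on $H_1(\B)$, for every matrix-valued function $\psi$ analytic near $\overline\B$. In particular, by (\ref{moeb}), $\varphi_a(T)$ is a row contraction.

By a {\it weight} on $\E$ with constant $C_0$ we mean a norm continuous map $w:\B\to L(\E,\E')$ such that $w(0)$ is bounded below and
\begin{align*}
&{\rm(W1)}\qquad\|w(\zeta)x\|\le C_0\|w(z)x\|\qquad(\zeta\in E(z)),\\
&{\rm(W2)}\qquad\|w(z)x\|\le C_0\|w(rz)x\|\qquad(0\le r\le1)
\end{align*}
for all $z\in\B$ and $x\in\E$. Weights are bounded, and tensor products of weights are weights.

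Let $\Lambda^j$ be the space with orthonormal basis $dz_{i_1}\wedge\dots\wedge dz_{i_j}$ $(i_1<\dots<i_j)$. For a commuting row contraction $T\in L(H)^n$ and $z\in\overline\B$, we define
\[
\Delta_T(z)=1_H-\sum_i\overline z_iT_i,\qquad\eta_z=\sum_i\overline z_i\,dz_i,
\]
\[
w_j^T(z)x=\big(\Delta_T(z)^{j/2}x,\ \Delta_T(z)^{(j-1)/2}\,\eta_z\wedge x\big)\qquad(x\in\Lambda^j\otimes H,\ 2\le j\le n).
\]
The powers are defined by the binomial series. A point $y\in\overline\B$ is regarded as a row contraction on $\C$, so that $|\Delta_y|=\delta_y$.

\begin{lem}\label{weights}
The functions $\Delta_T^s$ $(0\le s\le n)$ and $w_j^T$ are antianalytic weights with a constant depending only on $n$.
\end{lem}

\proof
Let $\zeta\in E(z)$ and $a=\varphi_z(\zeta)$. By (\ref{moeb}),
\[
\Delta_T(\zeta)^s=(1-\langle z,a\rangle)^{-s}\,\Delta_{\varphi_z(T)}(a)^s\,\Delta_T(z)^s.
\]
This gives (W1) for $\Delta_T^s$. Since
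\[
|\eta_z-\eta_\zeta|\lesssim\rho(z)^{1/2}\quad\mbox{and}\quad\|\Delta_T(z)^{-1/2}\|\lesssim\rho(z)^{-1/2},
\]
(W1) follows for $w_j^T$ as well.

The estimate $|1-u|\le2|1-ru|$ $(|u|\le1)$ and von Neumann's inequality show that $\|\Delta_T(z)^s\Delta_T(rz)^{-s}\|\le2^s$. This proves (W2) for $\Delta_T^s$, and for $w_j^T$ if $r\ge1/2$. For $r\le1/2$, the operators $w_j^T(rz)$ are uniformly bounded below.
\proofend

For a weight $w$, let $L^2(\mu_m,w)$ be the Hilbert space of measurable functions $g:\B\to\E$ with $wg\in L^2(\mu_m,\E')$. Let $A^2(\mu_m,w)$ be the closed subspace of its analytic elements. The next lemma is a variant of the Forelli--Rudin estimate (see Section 7.1 in \cite{Ru}).

\begin{lem}\label{bergman}
There is a number $m_0=m_0(n,C_0)$ such that, for $m\ge m_0$ and each weight $w$ with constant $C_0$,
\begin{enumerate}
\item[(i)] $P_m$ is a bounded projection from $L^2(\mu_m,w)$ onto $A^2(\mu_m,w)$, and the polynomials are dense in the latter space,
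\item[(ii)] if $w$ is antianalytic, then $\|P_m(wg)\|_m\le\|wg\|_{L^2(\mu_m)}\le2\|P_m(wg)\|_m$ for all polynomials $g$.
\end{enumerate}
\end{lem}

\proof
Put $a=\varphi_z(\zeta)$. Iterating (W1) along a geodesic we find $C$ and $\kappa$, depending only on $C_0$, with
\[
\|w(z)x\|\le C\rho(a)^{-\kappa}\|w(\zeta)x\|.
\]
In particular $L^2(\mu_m,w)\subset L^1(\mu_m,\E)$ for large $m$. So $P_m$ is defined on this space and reproduces its analytic elements. Let $m'=m/2-\kappa$. Formula (\ref{moeb}) yields
\[
\rho(z)^{m/2}\|w(z)P_mg(z)\|\le Cc_m\int\rho(a)^{m'}\rho(\zeta)^{m/2}\|w(\zeta)g(\zeta)\|\,d\tau(\zeta).
\]
The symmetric kernel $c_m\rho(a)^{m'}$ has integral $c_m/c_{m'}$ in each variable, and this quotient stays bounded as $m\to\infty$. By Schur's test $P_m$ is bounded.

By (W2), the dilations $g(r\,\cdot)$ of a function $g\in A^2(\mu_m,w)$ stay bounded in norm as $r\uparrow1$. Hence they converge weakly to $g$. Each of them is a uniform limit of polynomials. This proves (i).

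If $w$ is antianalytic, then (W1) and the Schwarz lemma give
\[
\|(w(z)-w(\zeta))x\|\le C|a|\rho(a)^{-\kappa}\|w(\zeta)x\|.
\]
The same Schur test shows that
\[
\|wg-P_m(wg)\|_{L^2(\mu_m)}\le C\,\frac{c_m}{c_{m'}}\Big(\int|a|\,d\mu_{m'}(a)\Big)\|wg\|_{L^2(\mu_m)}.
\]
The integral tends to $0$ as $m\to\infty$, and (ii) follows.
\proofend

We fix an integer $k>n$, depending only on $n$, such that Lemma \ref{bergman} applies for $m\ge2k+1$ to all weights from Lemma \ref{weights} and to all tensor products of two of them. We put
\[
R_m=\frac{(N+m+k)_k}{(m+k)_k},\qquad R=R_1,\qquad\mu=\mu_{2k+1}.
\]
Thus $R_m$ is a polynomial of degree $k$ in $N$. It acts bijectively on polynomials and on analytic functions. For a weight $w$, we define
\[
B(w)=\{f\in\mathcal O(\B,\E);\ \|f\|_{B(w)}=\|wRf\|_{L^2(\mu)}<\infty\}.
\]
By (\ref{shift}), $B(1_\E)=H_1(\B,\E)$ with equivalent norms.

\begin{lem}\label{hardy}
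Let $w$ be a weight, $y\in\overline\B$ and $s,s'\in[0,n]$. Suppose that $\psi\in\mathcal O(\B)$ satisfies $|N^l\psi|\le C_1\delta_y^{s-s'-l}$ for $0\le l\le k$. Then
\[
\|\psi f\|_{B(\delta_y^{s'}w)}\le C\|f\|_{B(\delta_y^sw)}\qquad(f\in\mathcal O(\B,\E)),
\]
where $C$ depends only on $n$, $C_0$ and $C_1$.
\end{lem}

\proof
The function $\delta_y^sw$ is a weight with a constant independent of $y$. By the Leibniz rule it therefore suffices to prove, for every weight $w$, the Hardy type inequality
\begin{equation}\label{H}
\int\delta_y^{-2l}\|wN^{k-l}f\|^2d\mu\lesssim\int\gamma^2d\mu\qquad(0\le l\le k),
\end{equation}
where $\gamma(z)=\|w(z)Rf(z)\|$. The case $l=0$ follows from the others, since $N^k$ is a linear combination of $R$ and lower powers of $N$.

Let $l\ge1$. A partial fraction expansion gives a polynomial $q$ with
\[
\frac{(k+1)_k\,x^{k-l}}{(x+k+1)_k}=\int_0^1t^xq(t)\,dt\qquad(x\ge0).
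\]
The left side is $O(x^{-l})$ as $x\to\infty$, so that $|q(t)|\lesssim(1-t)^{l-1}$. Moreover $N^{k-l}f(z)=\int_0^1q(t)(Rf)(tz)\,dt$. Put $r=1-t|z|\ge1-t$. Then $\int_0^1r^{-5/4}dt\lesssim\rho(z)^{-1/4}$. By (W2) and the Cauchy--Schwarz inequality,
\[
\|w(z)N^{k-l}f(z)\|^2\lesssim\Big(\int_0^1r^{l-1}\gamma(tz)\,dt\Big)^2\lesssim\rho(z)^{-1/4}\int_0^1r^{2l-3/4}\gamma(tz)^2dt.
\]
Let $d\mu'=\rho^{2k-n-1/4}dV$, and let $\nu$ be the image of $r^{2l-3/4}\delta_y(z)^{-2l}dt\,d\mu'(z)$ under the map $(t,z)\mapsto tz$. The left side of (\ref{H}) is dominated by $\int\gamma^2d\nu$.

We claim that $\nu(E(a))\lesssim\rho(a)^{2k+1}$. If $tz\in E(a)$, then $1-t\le r\asymp\rho(a)$ and $\delta_a(z)\le C\rho(a)$. Hence
\[
\nu(E(a))\lesssim\rho(a)^{2l+1/4}\int_{\{\delta_a\le C\rho(a)\}}\delta_y^{-2l}\,d\mu'.
\]
The standard volume estimate for Carleson boxes gives $\mu'\{\delta_v\le\epsilon\}\lesssim\epsilon^{2k+3/4}$, uniformly for $v\in\overline\B$ and $\epsilon>0$. On the part of the domain where $\delta_y\ge\rho(a)$ we use it with $v=a$. On the remaining part we use it with $v=y$ and sum over dyadic values of $\delta_y$; the sum converges because $2l<2k+3/4$. Both contributions to the last integral are $\lesssim\rho(a)^{2k+3/4-2l}$. This proves the claim.

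Since $Rf$ is analytic, (W1) implies that $\gamma(z)^2\lesssim\int_{E(z)}\gamma^2d\tau$. Consequently
\[
\int\gamma^2d\nu\lesssim\int\gamma(a)^2\nu(E(a))\,d\tau(a)\lesssim\int\gamma^2d\mu.
\]
\proofend

Taking $y=0$ and $\psi=z_i$, we see that $B(w)$ with the tuple $M_z$ is a Hilbert module.

\begin{cor}\label{commute}
\begin{enumerate}
\item[(i)] For each weight $w$ and $0\le s\le n$,
\[
\|(1-\langle\,\cdot\,,y\rangle)^sf\|_{B(w)}\asymp\|\delta_y^s\,wRf\|_{L^2(\mu)},
\]
uniformly for $y\in\overline\B$ and $f\in\mathcal O(\B,\E)$.
\item[(ii)] For each commuting row contraction $T$, the operators $(z_i-T_i)\Delta_T(z)^{-1/2}$ $(z\in\B)$ are bounded by a constant depending only on $n$.
\end{enumerate}
\end{cor}

\proof
For (i), apply Lemma \ref{hardy} to $\psi=(1-\langle\,\cdot\,,y\rangle)^{\pm s}$. For $y\in\B$, the function
\[
\psi(z)=(y_i-z_i)(1-\langle z,y\rangle)^{-1/2}
\]
satisfies $|N^l\psi|\lesssim\delta_y^{-l}$, because $|z-y|^2\le2\delta_y(z)$. By Lemma \ref{hardy} with $w=1$ and $s=s'=0$, its multiplier norm on $H_1(\B)$ is bounded independently of $y$. Drury's inequality gives (ii).
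\proofend

\sect{3}{Analytic models for syzygies}

Let $T\in L(H)^n$ be a commuting row contraction. We denote by $\Omega^j=\C[z]\otimes\Lambda^j\otimes H$ the space of $H$-valued polynomial $j$-forms. Let $d$ be the exterior derivative, and let $\iota:\Omega^j\to\Omega^{j-1}$ be the contraction with $\sum_i(z_i-T_i)\partial_i$. Thus $\iota$ is the Koszul differential of $z-T$, and it commutes with $M_z$. We put
\[
A=\sum_iT_i\partial_i,\qquad L_0=N-A=e^{-A}Ne^A,\qquad L=L_0+j\quad\mbox{on }\Omega^j,
\]
where $N$ and $A$ act on the coefficients. Conjugation of Cartan's formula with $e^A$ gives
\[
d\iota+\iota d=L.
\]
The operators $L_0$ and $L$ are diagonalizable on polynomials. So functions of them are defined, and functions of $L$ commute with $d$ and $\iota$.

\begin{lem}\label{toeplitz}
Let $1\le m\le n$, $0\le s\le n$ and $f\in\Omega^j$. Then
\begin{enumerate}
\item[(i)] $\|P_{m+2k}(\Delta_T^sR_mf)\|_{m+2k}\asymp\|(L_0+c)^sf\|_{m+2s}$ for each $c>s+m/2$,
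\item[(ii)] $\|P_{2k+1}(\Delta_T^s\,\eta\wedge Rf)\|_{2k+1}\asymp\|(L_0+c)^sdf\|_{3+2s}$ for each $c>s+3/2$,
\item[(iii)] $\|\iota f\|_j\lesssim\|L^{1/2}f\|_{j+1}$ if $j\ge2$.
\end{enumerate}
\end{lem}

\proof
Let $t>0$, and let $f=\sum_pf_p$ be the homogeneous expansion of $f$. Since $T$ is a row contraction,
\[
\|Af_{p+1}\|_t^2\le\sum_i\|\partial_if_{p+1}\|_t^2=(p+1)(p+t)\|f_{p+1}\|_t^2.
\]
Therefore
\[
2|\langle Af_{p+1},f_p\rangle_t|\le(p+1)\|f_{p+1}\|_t^2+(p+t)\|f_p\|_t^2.
\]
Summation shows that ${\rm Re}\,\langle(L_0+t/2)f,f\rangle_t\ge0$. We apply von Neumann's inequality for a half-plane on the invariant spaces of polynomials of bounded degree. For bounded analytic $\phi$ it gives
\begin{equation}\label{vN}
\|\phi(L_0)f\|_t\le\sup_{{\rm Re}\,x>-t/2}|\phi(x)|\ \|f\|_t.
\end{equation}

For $a,b>0$, put $G_a^b(x)=(b)_x/(a)_x$ and $Y_a=(N+a)^{-1}A$. Let $\nabla\phi(x)=\phi(x+1)-\phi(x)$. From $A\phi(N)=\phi(N+1)A$ we obtain
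\[
Y_bG_a^b(N)=G_a^b(N)Y_a,\qquad Y_a^r=\frac1{(N+a)_r}A^r,
\]
\[
\phi(L_0)=e^{-A}\phi(N)e^A=\sum_{r\ge0}\frac{(-1)^r}{r!}(\nabla^r\phi)(N)A^r.
\]
By induction, $\nabla^rG_a^{a+s}(x)=r!\binom srG_a^{a+s}(x)/(x+a)_r$. Thus $G_a^{a+s}(L_0)=G_a^{a+s}(N)(1-Y_a)^s$, and hence
\begin{equation}\label{G}
(1-Y_b)^sG_a^b(N)=G_{a+s}^b(N)\,G_a^{a+s}(L_0).
\end{equation}

Now let $a=m+k$ and $b=m+2k$, so that $R_m=G_a^b(N)$. On $H_b(\B)$ we have $M_{z_i}^*=(N+b)^{-1}\partial_i$. Therefore $P_b(\Delta_T^sg)=(1-Y_b)^sg$ for polynomials $g$. By (\ref{G}) and (\ref{shift}), the left side of (i) is comparable to $\|G_a^{a+s}(L_0)f\|_{m+2s}$. Both $a$ and $c$ exceed $s+m/2$. So by Stirling's formula, $G_a^{a+s}(x)/(x+c)^s$ and its reciprocal are bounded and analytic for ${\rm Re}\,x>-s-m/2$. Thus (i) follows from (\ref{vN}).

For $m=1$, we have
\[
P_b(\eta\wedge Rf)=(N+b)^{-1}d\,G_a^b(N)f=a^{-1}G_{a+1}^b(N)\,df.
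\]
Since $\Delta_T^s$ is antianalytic, $P_b(\Delta_T^s\,\eta\wedge Rf)$ is obtained by applying $(1-Y_b)^s$ to this polynomial. The preceding argument with $a+1$ in place of $a$ proves (ii).

For (iii) we take $m=j$. Note that
\[
R_j(z_i-T_i)=(z_i-T_i)R_j+z_i\,q(N)
\]
with a polynomial $q$ of degree $k-1$. By (\ref{shift}) and Corollary \ref{commute}(ii),
\[
\|(z_i-T_i)f\|_j\lesssim\|\Delta_T^{1/2}R_jf\|_{L^2(\mu_{j+2k})}+\|f\|_{j+2}.
\]
Since $j>(j+1)/2$, Lemma \ref{bergman}(ii) and part (i) bound the first term by a multiple of $\|L^{1/2}f\|_{j+1}$. By (\ref{vN}) the same bound holds for $\|f\|_{j+2}\le\|f\|_{j+1}$.
\proofend

The first two terms of our resolution come from dilation theory. We identify $H^n$ with $\Lambda^1\otimes H$. Let $D_T=(1_{H^n}-T^*T)^{1/2}$ be the defect operator of the row $T$, and let $\mathcal D_T$ be the closure of its range. We define $K(H)$ as the closure of $D_T\iota\Omega^2$ in $H_1(\B,\mathcal D_T)$.

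\begin{lem}\label{second}
There is an exact sequence of module maps
\[
0\to K(H)\to H_1(\B,\mathcal D_T)\to H_1(\B,\E_0)\oplus U\to H\to0,
\]
where $U$ carries a spherical unitary and $U=0$ if $T$ is pure. Moreover
\[
2\,\|D_T\iota f\|_1^2=\|d\iota f\|_3^2\qquad(f\in\Omega^2).
\]
\end{lem}

\proof
Let $\mathcal F$ be the full Fock space over $\C^n$. The minimal isometric dilation of $T$ \cite{Po} acts on $\mathcal K=H\oplus(\mathcal F\otimes\mathcal D_T)$ by
\[
V_i(h\oplus u)=T_ih\oplus\big(D_T(h\,dz_i)+e_i\otimes u\big).
\]
Let $\mathcal J$ be the smallest closed invariant subspace of $V$ containing the ranges of all commutators $[V_i,V_j]$. By the theorem of Bhat, Bhattacharyya and Dey \cite{BBD}, the tuple induced on $\mathcal K/\mathcal J$ is the standard commuting dilation of $T$ from \cite{MV,A1}. That is, $\mathcal K/\mathcal J\cong H_1(\B,\E_0)\oplus U$ with $U$ as stated.

Since $T$ commutes, $\mathcal J\subset\mathcal F\otimes\mathcal D_T$. Applying the commutators to vectors $0\oplus u$, we see that $\mathcal J$ contains the kernel of the symmetrization map $\mathcal F\otimes\mathcal D_T\to H_1(\B,\mathcal D_T)$. This map sends $[V_i,V_j](h\oplus0)$ to
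\[
D_T\big((z_i-T_i)h\,dz_j-(z_j-T_j)h\,dz_i\big)=D_T\iota(h\,dz_i\wedge dz_j).
\]
Hence the kernel $(\mathcal F\otimes\mathcal D_T)/\mathcal J$ of $\mathcal K/\mathcal J\to H$ equals $H_1(\B,\mathcal D_T)/K(H)$. This gives the exact sequence.

Let $\iota_0$ be the contraction with $\sum_iz_i\partial_i$. For $\omega=\iota f=\sum_i\omega_idz_i$, the relation $\iota\omega=0$ means that $\sum_iT_i\omega_i=\iota_0\omega$. Therefore
\[
\|D_T\omega\|_1^2=\|\omega\|_1^2-\|\iota_0\omega\|_1^2.
\]
For the norm $\|g\|_*^2=\sum_\alpha\alpha!\|g_\alpha\|^2$, the operators $d$ and $\iota_0$ are adjoint to each other. Let $\omega'$ be a $1$-form with coefficients homogeneous of degree $p$. Cartan's formula gives $\|d\omega'\|_*^2+\|\iota_0\omega'\|_*^2=(p+1)\|\omega'\|_*^2$. Division by $(p+1)!$ yields
\[
\tfrac12\|d\omega'\|_3^2+\|\iota_0\omega'\|_1^2=\|\omega'\|_1^2.
\]
It remains to sum over the homogeneous parts of $\omega$.
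\proofend

For $2\le j\le n$, we define the Hilbert module
\[
Q_j(H)=B(w_j^T).
\]
By Lemma \ref{bergman} it contains $\Omega^j$ as a dense subspace.

\begin{thm}\label{koszul}
The maps $\iota$ and $D_T\iota$ extend by continuity, and the sequence
\[
0\to Q_n(H)\stackrel{\iota}{\longrightarrow}\cdots\stackrel{\iota}{\longrightarrow}Q_2(H)\stackrel{D_T\iota}{\longrightarrow}K(H)\to0
\]
is exact. A surjective module map $H'\to H$ between commuting row contractions induces surjective module maps $Q_j(H')\to Q_j(H)$.
\end{thm}

\proof
Let $\mathcal Z_j$ be the completion of the space of closed scalar polynomial $j$-forms in the norm $\|\cdot\|_{j+1}$, so that $\mathcal Z_{n+1}=0$. For $f\in\Omega^j$, define
\[
J_jf=(a,b)=\big(L^{j/2-1}d\iota f,\ L^{(j-1)/2}df\big).
\]
This is a bijection from $\Omega^j$ onto the pairs of closed forms in $\Omega^j\times\Omega^{j+1}$. Its inverse is determined by
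\[
L^{j/2}f=a+\iota L^{-1/2}b.
\]
By Lemma \ref{toeplitz}(iii), $\|\iota L^{-1/2}b\|_{j+1}\lesssim\|b\|_{j+2}$. Hence
\begin{align*}
\|a\|_{j+1}+\|b\|_{j+2}&\asymp\|L^{j/2}f\|_{j+1}+\|L^{(j-1)/2}df\|_{j+2}\\
&\asymp\|P_{2k+1}(w_j^TRf)\|_{2k+1}\asymp\|f\|_{Q_j(H)}.
\end{align*}
In the second step we used Lemma \ref{toeplitz}(i) with $m=1$, $s=j/2$, $c=j$, and Lemma \ref{toeplitz}(ii) with $s=(j-1)/2$, $c=j+1$. The last step is Lemma \ref{bergman}(ii). Thus $J_j$ extends to a topological isomorphism
\[
J_j:Q_j(H)\longrightarrow(\mathcal Z_j\oplus\mathcal Z_{j+1})\otimes H.
\]

In these coordinates $\iota$ is the map $(a,b)\mapsto(0,a)$. For $j=2$, Lemma \ref{second} gives $2\|D_T\iota f\|_1^2=\|a\|_3^2$. Continuity and exactness follow. A module map $\pi:H'\to H$, applied to the coefficients of forms, commutes with $M_z$, $d$, $\iota$ and $L$. In the coordinates $J_j$ it is the operator $1\otimes\pi$, which is onto if $\pi$ is onto.
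\proofend

\sect{4}{Finite free resolutions}

Let $\mathcal C$ be the class of Hilbert modules which are isomorphic, by an invertible module map, to a pure commuting row contraction. It is stable under closed submodules, quotients and finite direct sums. By Lemma \ref{second} it consists precisely of the images of free modules under surjective module maps.

The commutant lifting theorem (Theorem 5.1 in \cite{BTV}) says that a module map between quotients of free modules lifts to a module map between the free modules. Consequently every module map from a free module to $X''$ lifts through every surjective module map $X\to X''$ with $X\in\mathcal C$. We call a module {\it projective} if it is isomorphic to the range of an idempotent module map on a free module. These modules have the same lifting property.

Thus $\mathcal C$ has enough projectives. Schanuel's lemma and the long exact ${\rm Ext}$-sequence hold in $\mathcal C$ with their usual proofs. We write $\pd X$ for the least length of a projective resolution of $X\in\mathcal C$.

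\begin{lem}\label{homological}
\begin{enumerate}
\item[(i)] If $0\to X_r\to\dots\to X_0\to X\to0$ is exact in $\mathcal C$ and $\pd X_i\le p$ for all $i$, then $\pd X\le p+r$.
\item[(ii)] If $\pd X\le p$ and $p\ge1$, then $X$ has a free resolution of length $p$.
\end{enumerate}
\end{lem}

\proof
Part (i) follows from the long exact ${\rm Ext}$-sequence by induction on $r$. For (ii), choose an exact sequence
\[
0\to Q\to F_{p-1}\to\dots\to F_0\to X\to0
\]
with free $F_i$. By Schanuel's lemma $Q$ is projective, say $Q\oplus Q'\cong F'$ with $F'$ free. The free module $F=\ell^2(F')$ satisfies
\[
Q\oplus F\cong Q\oplus\ell^2(Q)\oplus\ell^2(Q')\cong F
\]
(Eilenberg's trick). Now add the identity map of $F$ in degrees $p$ and $p-1$.
\proofend

The modules $Q_j(H)$ are not projective in general, as will follow from \S5. They are projective if $H$ is itself one of our Besov spaces.

\begin{thm}\label{projective}
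Let $w$ be a weight on $\E$ of the form $1_\E$ or $w_j^T$. Suppose that $X=B(w)$ has an equivalent Hilbert space norm for which its multiplication tuple is a row contraction. Then the modules $Q_i(X)$ $(2\le i\le n)$, formed with this norm, are projective.
\end{thm}

\proof
We write $\lambda$ for the variable of the functions in $X$, $M_\lambda$ for the tuple on $X$, and $S$ for the tuple $M_z$ on $H_1(\B)$. Since $|\eta_z-\eta_\lambda|^2\le2\delta_\lambda(z)$, the weights belonging to scalar tuples have the symmetry property
\begin{equation}\label{sym}
\|w_i^\lambda(z)x\|\asymp\|w_i^z(\lambda)x\|\qquad(z,\lambda\in\overline\B,\ x\in\Lambda^i).
\end{equation}
The polynomials $f(z,\lambda)$ with values in $\Lambda^i\otimes\E$ are dense in $Q_i(X)$. Let $R_z$ and $R_\lambda$ denote the action of $R$ in the two variables. Then
\begin{align*}
\|f\|^2_{Q_i(X)}&\asymp\int\|w_i^{M_\lambda}(z)R_zf(z,\cdot)\|^2_{B(1\otimes w)}\,d\mu(z)\\
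&\asymp\iint\|(w_i^\lambda(z)\otimes w(\lambda))R_zR_\lambda f(z,\lambda)\|^2\,d\mu(\lambda)\,d\mu(z)\\
&\asymp\iint\|(w_i^z(\lambda)\otimes w(\lambda))R_zR_\lambda f(z,\lambda)\|^2\,d\mu(z)\,d\mu(\lambda)\\
&\asymp\int\|(w_i^S(\lambda)\otimes w(\lambda))R_\lambda f(\cdot,\lambda)\|_1^2\,d\mu(\lambda).
\end{align*}
For the second line, note that $\Delta_{M_\lambda}(z)^s$ is the multiplication with $(1-\langle\lambda,z\rangle)^s$, and apply Corollary \ref{commute}(i) in the variable $\lambda$ with $y=z$. The third line is (\ref{sym}). The fourth is Corollary \ref{commute}(i) in the variable $z$, with the constant weight and $y=\lambda$.

Consider the weight $W=w_i^S\otimes w$ on $H_1(\B)\otimes\Lambda^i\otimes\E$. The action of $S$ on the values makes $L^2(\mu,W)$ a Hilbert module. The polynomials in $(z,\lambda)$ are dense in its submodule $A^2(\mu,W)$. The above estimates therefore show that $R_\lambda$ extends to a module isomorphism
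\[
Q_i(X)\cong A^2(\mu,W).
\]
By Lemma \ref{bergman} and the choice of $k$, the Bergman projection in $\lambda$ is a bounded projection from $L^2(\mu,W)$ onto $A^2(\mu,W)$. Its kernel function is scalar, so it commutes with $S$.

It remains to see that $L^2(\mu,W)$ is isomorphic to a free module. Let $\Pi_\lambda$ be the orthogonal projection of $\Lambda^i$ onto the kernel of $\eta_\lambda\wedge\,$. The operator
\[
v(\lambda)=\Delta_S(\lambda)^{i/2}\otimes\Pi_\lambda+\Delta_S(\lambda)^{(i-1)/2}\otimes(1-\Pi_\lambda)\qquad(\lambda\in\B)
\]
is invertible and commutes with $S$. Since $|\eta_\lambda\wedge x|=|\lambda|\,|(1-\Pi_\lambda)x|$ on $\Lambda^i$, we have $\|v(\lambda)x\|\asymp\|w_i^S(\lambda)x\|$ for $|\lambda|\ge1/2$. For $|\lambda|\le1/2$, both sides are comparable to $\|x\|$. Hence the multiplication with $v\otimes(w^*w)^{1/2}$ is a module isomorphism from $L^2(\mu,W)$ onto the free module $H_1(\B)\otimes L^2(\mu,\Lambda^i\otimes\E)$.
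\proofend

\begin{lem}\label{inC}
For every commuting row contraction $T\in L(H)^n$, the modules $Q_j(H)$ belong to $\mathcal C$.
\end{lem}

\proof
By Lemma \ref{second} and Theorem \ref{koszul}, $Q_j(H)$ is isomorphic to a quotient of $Q_j(H_1(\B,\E_0))\oplus Q_j(U)$. The first summand is projective by Theorem \ref{projective} with $w=1_{\E_0}$.

By the spectral theorem we may assume that $U=L^2(\sigma)$ and that its tuple is the multiplication with a measurable function $\lambda$ with values in $\partial\B$. Formula (\ref{sym}) and Corollary \ref{commute}(i) give
\[
\|f\|^2_{Q_j(U)}=\iint\|w_j^\lambda(z)Rf(z)\|^2d\mu(z)\,d\sigma\asymp\int\|w_j^S(\lambda)f\|_1^2\,d\sigma
\]
for $U$-valued polynomial $j$-forms $f$. Thus $f\mapsto w_j^S(\lambda)f$ extends to an isomorphism from $Q_j(U)$ onto a closed submodule of $H_1(\B)\otimes L^2(\sigma,\Lambda^j\oplus\Lambda^{j+1})$.
\proofend

We can now prove the syzygy theorem.

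\begin{thm}\label{main}
A commuting tuple $T\in L(H)^n$ is similar to a row contraction if and only if there is an exact sequence of module maps
\[
0\to H_1(\B,\E_{2n})\to\cdots\to H_1(\B,\E_1)\to H_1(\B,\E_0)\oplus U\to H\to0,
\]
where $U$ carries a spherical unitary. One can choose $U=0$ if and only if $T$ is similar to a pure row contraction.
\end{thm}

\proof
Quotients of (pure) row contractions are (pure) row contractions. So the existence of the sequence implies the stated similarity.

Conversely, let $T$ be a commuting row contraction. By Lemma \ref{inC} we can renorm $X=Q_j(H)=B(w_j^T)$ so that it becomes a pure row contraction. Lemma \ref{second} and Theorem \ref{koszul}, applied to $X$, give an exact sequence
\[
0\to Q_n(X)\to\dots\to Q_2(X)\to F_1\to F_0\to X\to0
\]
with free modules $F_0,F_1$. By Theorem \ref{projective} this is a projective resolution. Hence $\pd Q_j(H)\le n$ for $j=2,\dots,n$.

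Theorem \ref{koszul} for $H$ and Lemma \ref{homological}(i) now give
\[
\pd K(H)\le n+(n-2).
\]
By Lemma \ref{homological}(ii), $K(H)$ has a free resolution of length $2n-2$. Joining it to the sequence from Lemma \ref{second} completes the proof.
\proofend

Recall that the module maps between free modules are the multiplication operators $M_\theta$ with operator-valued multipliers $\theta$. So Theorem \ref{main} contains the following extension of the Beurling--Lax--Halmos theorem.

\begin{cor}\label{beurling}
Let $m\ge1$, and let $M\subset H_m(\B,\E)$ be a closed invariant subspace for $M_z$. Then $M$ and $H_m(\B,\E)/M$ have free resolutions of length at most $2n$. If $m=1$, then $M$ has a free resolution of length at most $2n-1$.
\end{cor}

\proof
For $m\ge1$, the tuple $M_z$ on $H_m(\B,\E)$ is a pure row contraction. Hence so are its restrictions and quotients. For $m=1$, the module $M$ is a first syzygy of $H_1(\B,\E)/M$, so that $\pd M\le2n-1$.
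\proofend

We also obtain the relation between finite resolutions and the inner resolution asked for in \cite{Sa}.

\begin{cor}\label{split}
Let $H\in\mathcal C$, and let $M_{\theta_p}:F_p\to F_{p-1}$ $(p\ge1)$ be the maps in any free resolution of $H$, for instance in the inner one. For $p\ge1$, the module $H$ has a free resolution of length at most $p$ if and only if there is a multiplier $\psi$ with $\theta_{p+1}\psi\,\theta_{p+1}=\theta_{p+1}$. Such a multiplier exists for every $p\ge2n$.
\end{cor}

\proof
By Schanuel's lemma and Lemma \ref{homological}(ii), the first condition means that $\im M_{\theta_p}\cong F_p/\im M_{\theta_{p+1}}$ is projective. Equivalently, $\im M_{\theta_{p+1}}$ is the range of an idempotent module map on $F_p$. Any such idempotent lifts through $M_{\theta_{p+1}}$ to a map $M_\psi$ as required. Conversely, if $\psi$ is given, then $M_{\theta_{p+1}}M_\psi$ is such an idempotent. The last assertion follows from Theorem \ref{main}.
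\proofend

\sect{5}{Resolutions of backward Bergman shifts}

Let $e=\lfloor n/2\rfloor$ and $m=e+1/2$. We identify the unit ball $\B'\subset\C^e$ with $\B\cap(\C^e\times\{0\})$. On the weighted Bergman space $H=H_m(\B')$ consider the tuple
\[
T=(M_{z_1}^*,\dots,M_{z_e}^*,0,\dots,0)\in L(H)^n.
\]
Since $\sigma_T^p(1_H)$ is the Toeplitz operator with symbol $|z|^{2p}$, this is a pure commuting row contraction. For $\lambda\in\B'$, the function $x(\lambda)=(1-\sum_iz_i\lambda_i)^{-m}\in H$ is a joint eigenvector of $T$ with eigenvalue $\lambda$. It depends analytically on $\lambda$ and has norm $\rho(\lambda)^{-m/2}$.

We show that a short resolution would turn these eigenvectors into an analytic section which decays too fast at $\partial\B'$. The forms $u_q$ below are built from pointwise minimal inverses, as in the theory of residue currents \cite{AW}.

\begin{thm}\label{lower}
Every free resolution of this module $H$ has length at least $n+e=\lfloor3n/2\rfloor$.
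\end{thm}

\proof
Assume that there is a resolution by modules $F_p=H_1(\B,\E_p)$ with $\E_p=0$ for $p\ge n+e$. Let $\Theta_0:F_0\to H$ and $\Theta_p=M_{\theta_p}$ $(p\ge1)$ be its maps.

{\it Step 1: localization.} For $\lambda\in\B$, the Koszul complex of $M_z-\lambda$ on $F_p$, augmented by the evaluation at $\lambda$, is exact (Proposition 2.6 in \cite{GRS}). As in \cite{Gr}, a diagram chase identifies the homology of $(\E_\bullet,\theta_\bullet(\lambda))$ with ${\rm Tor}_\bullet^{\C[z]}(H,\C_\lambda)$, that is, with the Koszul homology of $T-\lambda$. This homology vanishes in degrees $p>n$. In degree $n$ it is the joint eigenspace of $T$ at $\lambda$.

The chase can be carried out with bounded linear maps. Hence $\im\theta_{n+1}(\lambda)$ is the kernel of a continuous map $\Ker\theta_n(\lambda)\to H$, and so it is closed. It follows that the operators
\[
\Box_p(\lambda)=\theta_p(\lambda)^*\theta_p(\lambda)+\theta_{p+1}(\lambda)\theta_{p+1}(\lambda)^*\qquad(p>n)
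\]
are invertible. This conclusion holds for every free resolution of every module in $\mathcal C$.

Let $(\lambda_\nu)$ be dense in $\B$. Up to a scalar weight, composition with $\varphi_{\lambda_\nu}$ is unitary on free modules. So the multipliers $\bigoplus_\nu\theta_p\circ\varphi_{\lambda_\nu}$ again form a free resolution of a module in $\mathcal C$. Applying our conclusion to this resolution at the point $0$, we find that $\Box_p^{-1}$ is bounded on $\B$ for $p>n$.

{\it Step 2: a decaying section.} The ring $\mathcal O=\mathcal O(\overline\B)$ acts on all modules in $\mathcal C$, and module maps are $\mathcal O$-linear. Fix bounded linear operators $s_p$ with $\Theta_ps_p=1$ on $\im\Theta_p$. Let $\lambda\in\B'$, and let $\xi\in\mathcal O^n$ vanish at $\lambda$. Let $\iota_\xi$ be the Koszul differential of $\xi$ on $\mathcal O\otimes\Lambda^\bullet$. The formulas
\[
\psi_0(1)=s_0x(\lambda),\qquad\psi_p(dz_I)=s_p\psi_{p-1}(\iota_\xi dz_I)\quad(|I|=p)
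\]
define an $\mathcal O$-linear chain map $\psi_\bullet:\mathcal O\otimes\Lambda^\bullet\to F_\bullet$ with $\Theta_0\psi_0(1)=x(\lambda)$. Put
\[
a_\xi=\big(\psi_n(dz_1\wedge\dots\wedge dz_n)\big)(\lambda)\in\Ker\theta_n(\lambda).
\]
Any two chain maps with $\Theta_0\psi_0(1)=x(\lambda)$ are homotopic. Since $\xi(\lambda)=0$, they give the same vector $a_\xi$ modulo $\im\theta_{n+1}(\lambda)$.

For $\xi=z-\lambda$ we obtain a vector $a(\lambda)$ which depends analytically on $\lambda\in\B'$. Under the identification from Step 1, its homology class corresponds to $\pm x(\lambda)$. Thus
\begin{equation}\label{nonzero}
a(\lambda)\notin\im\theta_{n+1}(\lambda)\qquad(\lambda\in\B').
\end{equation}

Next take $\xi=\varphi_\lambda$. Its components are contractive multipliers, and the evaluation at $\lambda$ on $F_n$ has norm at most $\rho(\lambda)^{-1/2}$. Hence $\|a_{\varphi_\lambda}\|\lesssim\rho(\lambda)^{-(m+1)/2}$. The explicit formula for $\varphi_\lambda$ shows that $\varphi_\lambda(z)=\Phi(z)(z-\lambda)$, where $\Phi$ is a matrix over $\mathcal O$ with $|\det\Phi(\lambda)|=\rho(\lambda)^{-(n+1)/2}$. The exterior powers of its transpose form a chain map between the two Koszul complexes. Therefore $a_{\varphi_\lambda}\equiv\det\Phi(\lambda)\,a(\lambda)$ modulo $\im\theta_{n+1}(\lambda)$. Since $n\ge2e$, we conclude that
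\begin{equation}\label{decay}
{\rm dist}\big(a(\lambda),\im\theta_{n+1}(\lambda)\big)\lesssim\rho(\lambda)^{(n-m)/2}\le\rho(\lambda)^{e/2-1/4}.
\end{equation}

{\it Step 3: a $\db$-cocycle.} From now on we work on $\B'$. For a vector-valued $q$-form $u$, let $|u|_B(\lambda)=|(\varphi_\lambda^*u)(0)|$ be its invariant norm. The Euclidean norm satisfies
\begin{equation}\label{euclid}
|u|\le\rho^{-(q+1)/2}|u|_B.
\end{equation}
The functions $\theta_p$ are bounded and analytic, so $|d\theta_p|_B$ is bounded. For $p>n$, put $\theta_p^+=\Box_p^{-1}\theta_p^*$. By Step 1 these functions are smooth and bounded, and $|\db\theta_p^+|_B$ is bounded. Pointwise, $\theta_p\theta_p^+$ is the orthogonal projection onto $\im\theta_p$. With $\Pi=1-\theta_{n+1}\theta_{n+1}^+$ we define $\E_{n+q}$-valued $(0,q)$-forms by
\[
u_0=\Pi a,\qquad u_q=\theta_{n+q}^+\db u_{q-1}\quad(q\ge1).
\]
Then $u_e=0$ by our assumption, and
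\begin{equation}\label{cocycle}
\db u_q=\theta_{n+q+1}u_{q+1}\qquad(0\le q<e).
\end{equation}
Indeed, $\db u_0=-\theta_{n+1}\db(\theta_{n+1}^+a)$ has values in $\im\theta_{n+1}$. If (\ref{cocycle}) holds for $q-1$, then $\theta_{n+q}\db u_q=0$. So $\db u_q$ has values in $\im\theta_{n+q+1}$ by Step 1, and (\ref{cocycle}) holds for $q$.

From $\Pi\theta_{n+1}=0$ we get $(\db\Pi)\theta_{n+1}=0$, and hence $\db u_0=(\db\Pi)u_0$. For $q\ge1$ we have $\db u_q=\db\theta_{n+q}^+\wedge\db u_{q-1}$. Thus (\ref{decay}) implies that
\[
|u_q|_B\lesssim\rho^{e/2-1/4}\qquad(0\le q<e).
\]
By (\ref{euclid}), $|u_q|\lesssim\rho^{-1/4}$. In particular these forms are square integrable.

Let $\chi$ be smooth with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and put $\chi_\epsilon=\chi(\rho/\epsilon)$. Then $|\db\chi_\epsilon|_B$ is bounded uniformly in $\epsilon$. By (\ref{euclid}), $|\db\chi_\epsilon\wedge u_q|\lesssim\rho^{-3/4}$. Hence $\db\chi_\epsilon\wedge u_q\to0$ in $L^1$ as $\epsilon\to0$. So if we extend all forms by zero, then (\ref{cocycle}) holds on $\C^e$ in the sense of distributions.

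{\it Step 4: the contradiction.} We use the solution of the $\db$-Cauchy problem (Section 9.1 in \cite{CS}). For $1\le q\le e-1$, every $\db$-closed square integrable $(0,q)$-form on $\C^e$ with support in $\overline{\B'}$ equals $\db v$ for a square integrable form $v$ with support in $\overline{\B'}$. The solution is given by a bounded linear operator, so the result holds for forms with values in a Hilbert space. For such $v$ we have $\db(\theta_pv)=\theta_p\db v$ on $\C^e$, as one sees by approximating $\theta_p$ by its dilations.

Put $v_e=0$. By (\ref{cocycle}) and the relations $\theta_p\theta_{p+1}=0$, we can solve successively
\[
\db v_q=u_q-\theta_{n+q+1}v_{q+1}\qquad(q=e-1,\dots,1),
\]
since at each stage the right side is $\db$-closed. For the same reason $u_0-\theta_{n+1}v_1$ is $\db$-closed on $\C^e$. It has compact support and therefore vanishes. Thus $u_0(\lambda)$, and with it $a(\lambda)$, lies in $\im\theta_{n+1}(\lambda)$ for almost every $\lambda\in\B'$. This contradicts (\ref{nonzero}).
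\proofend

Let $g_n$ be the least integer such that every pure commuting row contraction in $n$ variables has a free resolution of length at most $g_n$. The Wold decomposition gives $g_1=1$. Theorems \ref{main} and \ref{lower} show that
\[
\lfloor3n/2\rfloor\le g_n\le2n.
\]
We do not know the exact value of $g_n$ for any $n\ge2$.

\end{document}
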